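\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\crt}{^{\scriptscriptstyle CRT}}
\newcommand{\ct}{\textit{CRT}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}

\title{The Range and Completeness of United $K$-theory with Traces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the range of united $K$-theory, paired with traces, on the real
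C*-algebras whose complexification is separable, simple, nuclear, $\cZ$-stable
and satisfies the UCT. We also prove that this invariant classifies the unital
ones. In particular, the Jiang--Su algebra has exactly one real form.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we take the range theorem for united $K$-theory beyond the purely
infinite case. Boersema showed in \cite{Range} that every countable acyclic
\ct-module comes from a real Kirchberg algebra, and Boersema, Ruiz and Stacey
\cite{BRS} completed this to a classification. We will add traces to the
invariant and find its range on the real forms of all classifiable C*-algebras.
We will then show that, for unital algebras, the enlarged invariant is complete.

A real C*-algebra $A$ is the fixed point algebra of the conjugation
$x\mapsto\ol x$ on its complexification $A_\C$, and is called a real form of
$A_\C$. Its united $K$-theory $K\crt(A)$ consists of $KO_*(A)$,
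$KU_*(A)=K_*(A_\C)$ and $KT_*(A)$, together with the natural operations among
them \cite{Kunneth}. If $A$ is separable, this is a countable acyclic \ct-module
$M=(M^O,M^U,M^T)$ in the sense of Bousfield \cite{Bou}. We need to name only two
operations: the complexification $c\colon M^O\to M^U$, and the involution
$\psi_U$ of $M^U$, which is induced by the conjugation.

A complex C*-algebra is \emph{classifiable} if it is separable, simple, nuclear,
absorbs the Jiang--Su algebra $\cZ$, and satisfies the universal coefficient
theorem (UCT). We call a real C*-algebra $A$ classifiable if $A_\C$ is. A
\emph{real Kirchberg algebra} will mean a classifiable $A$ with $A_\C$ purely
infinite.

Write $T_+(A)$ for the cone of densely defined traces on $A_\C$ (traces are
always lower semicontinuous), and $T(A)$ for the tracial states on $A_\C$. These
carry the involution $\ol\tau(x)=\ol{\tau(\ol x)}$. Traces pair with $KU_0(A)$ by
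$\rho_A(x)(\tau)=\tau_*(x)$, and $\tau_*(\psi_Ux)=\ol\tau_*(x)$. Suppose that $A$
is classifiable. The traces taking the value $1$ on a fixed non-zero, positive,
conjugation invariant element of the Pedersen ideal form an invariant base of
$T_+(A)$. This base is a metrizable Choquet simplex, and it is empty exactly when
$A$ is a Kirchberg algebra. We are led to the following definition.

\begin{defn}
A \emph{datum} $(M,\Delta,\theta,\rho)$ consists of a countable acyclic
\ct-module $M$, a metrizable Choquet simplex $\Delta$ (possibly empty), a
continuous affine involution $\theta$ of $\Delta$, and a homomorphism
$\rho\colon M^U_0\to\Aff(\Delta)$ with $\rho(\psi_Ux)=\rho(x)\circ\theta$. A real
C*-algebra $A$ \emph{realizes} the datum if there are an isomorphism
$K\crt(A)\cong M$ and an affine homeomorphism of $\Delta$ onto a base of $T_+(A)$
under which $\theta$ and $\rho$ become $\tau\mapsto\ol\tau$ and $\rho_A$.
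\end{defn}

\begin{thm}\label{range}
Let $(M,\Delta,\theta,\rho)$ be any datum.
\begin{enumerate}
\item Let $\Sigma\colon\Delta\to(0,\infty]$ be lower semicontinuous and affine,
with $\Sigma\circ\theta=\Sigma$. Then the datum is realized by a non-unital
classifiable real C*-algebra with $\|\tau\|=\Sigma(\tau)$ for all
$\tau\in\Delta$.
\item Let $m\in M_0^O$ satisfy $\rho(c(m))=1$. Then the datum is realized by a
unital classifiable real C*-algebra $A$ with $[1_A]=m$ and $T(A)=\Delta$.
\end{enumerate}
\end{thm}

All of the hypotheses are necessary, so this is the whole range of the invariant.
The case $\Delta=\emptyset$ is the main theorem of \cite{Range}. Taking $\Delta$
to be a point and $\rho=0$, we see for instance that every countable acyclic
\ct-module also comes from a stably projectionless simple algebra.

\begin{thm}\label{class}
Let $A$ and $B$ be unital classifiable real C*-algebras. Then $A\cong B$ if and
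only if
\[
(K\crt(A),[1_A],T(A),\tau\mapsto\ol\tau,\rho_A)\cong
(K\crt(B),[1_B],T(B),\tau\mapsto\ol\tau,\rho_B).
\]
Moreover, every isomorphism of these invariants is induced by an isomorphism of
the algebras.
\end{thm}

Thus the isomorphism classes of unital classifiable real C*-algebras correspond
bijectively to those of the data with a distinguished element $m$ as in
Theorem~\ref{range}(2). No regularity is assumed beyond that of the
complexification. We do not prove uniqueness for non-unital algebras, because
Section~\ref{iso} rests on a theorem about complex algebras that we have only in
the unital case.

For complex algebras, the range of the invariant is due to Elliott
\cite{Elliott} and, in the generality above, to Gong and Lin \cite{GL}. We refer
to \cite{CGSTW} for the unital classification and its history. For real algebras,
the case of Theorem~\ref{class} without traces is \cite{BRS}. The earlier
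classification results with traces that we know of concern special classes,
notably real AF algebras \cite{Giordano,GH} and simple real approximate interval
algebras \cite{StaceyAI}, along with Stacey's theorem that a UHF algebra absorbing
$M_{2^\infty}$ has a unique real form \cite{StaceyCAR}. The untwisted groupoid
models of Ivanov and Raad \cite{IR} provide a real form of every stably finite
classifiable algebra, but do not prescribe its united $K$-theory.

In Section~\ref{first} we attach traces to a real Kirchberg algebra by extending
it by an ideal with zero $K$-theory. The extension theory that we use is due to
Lin and Ng \cite{LN} and to Gabe, Lin and Ng \cite{GLN}. In Section~\ref{simple}
we iterate this step to obtain a simple algebra, which proves
Theorem~\ref{range}. The same construction embeds two algebras with equal
invariants into a third, by maps that are isomorphisms on the invariant. It then
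remains to turn such an embedding into an isomorphism. Schafhauser \cite{Sch} has
done this for complex algebras. We descend his result to $\R$ in
Section~\ref{iso}, using approximately central copies of the $3$-sphere with its
antipodal map, which we construct in Section~\ref{spheres}. This is a conjugate
linear version of finite Rokhlin dimension with commuting towers \cite{HP}, and
we use it in the manner of a sequentially split homomorphism \cite{BS}.
Section~\ref{example} contains an application.

Two results of Boersema will be needed throughout. They are Theorem~1.2 and
Propositions~3.4 and~4.1 in the arXiv version of \cite{Range}. The first comes
from \cite[Section~2.3]{Bou}, and the second is a real version of a construction
of Kumjian \cite{Kumjian}.

\begin{thm}\label{tools}~
\begin{enumerate}
\item A morphism of acyclic \ct-modules that is bijective on the complex part is
an isomorphism.
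\item Let $F$ be a separable real C*-algebra such that $F_\C$ is nuclear and
satisfies the UCT. Then there are a real Kirchberg algebra $G$ and an injective
homomorphism $j\colon F\to G$ inducing an isomorphism on united $K$-theory. We may
take $G$ to be stable. If $F$ is unital, we may instead take $G$ and $j$ to be
unital.
\end{enumerate}
\end{thm}

\section{The First Construction}\label{first}

Fix a non-empty metrizable Choquet simplex $\Delta$ and a continuous affine
involution $\theta$ of it. In this section and the next we treat two cases at
once. In the \emph{unital case}, the algebras called $E$, $F$ and $G$ are unital,
as are all homomorphisms defined on them. In the \emph{non-unital case}, these
algebras are non-unital.

Let $\cW$ be the Razak--Jacelon algebra \cite{Razak,Jacelon}. It is classifiable
and non-unital, $K_*(\cW)=0$, and its densely defined traces are the multiples of
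one tracial state. Let $N$ be the tensor product of $\cW$ with a unital simple AF
algebra whose trace simplex is $\Delta$ \cite{Blackadar}. Then $N$ is a complex
classifiable algebra with $K_*(N)=0$, stable rank one and strict comparison. Its
densely defined traces are bounded, and its tracial state space is $\Delta$. By
Dini's theorem, the traces of an increasing approximate unit tend to $1$ uniformly
on $\Delta$. Hence $N$ has continuous scale, and the extensions of the traces to
the multiplier algebra $\cM(N)$ depend continuously on $\tau\in\Delta$. Let
$\pi\colon\cM(N)\to Q=\cM(N)/N$ be the quotient map.

\begin{defn}
A \emph{marked algebra} is a separable real C*-algebra $F$, with $F_\C$ nuclear
and satisfying the UCT, together with a map $\sigma\colon\Delta\to T(F)$ such that
\begin{enumerate}
\item $\ol{\sigma(\tau)}=\sigma(\theta\tau)$ for all $\tau\in\Delta$, and
\item there is a homomorphism $e\colon F_\C\to\cM(N)$ with $\pi e$ injective and
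$\sigma(\tau)=\tau\circ e$ for all $\tau\in\Delta$.
\end{enumerate}
In particular $\sigma$ is continuous and affine.
\end{defn}

\begin{prop}\label{extension}
Let $G$ be a real Kirchberg algebra and let $\rho\colon KU_0(G)\to\Aff(\Delta)$ be
a homomorphism with $\rho(\psi_Ux)=\rho(x)\circ\theta$. In the unital case, assume
that $\rho([1])=1$. Then there are a marked algebra $(E,\sigma)$, with $\sigma$
injective, and a surjection $q\colon E\to G$ with the following properties.
\begin{enumerate}
\item The map $q$ induces an isomorphism on united $K$-theory, and
$\sigma(\tau)_*(x)=\rho(q_*x)(\tau)$ for $x\in KU_0(E)$.
\item The algebra $E_\C$ is $\cZ$-stable, its densely defined traces are bounded,
and every $x\in E_\C$ with $q(x)\neq0$ is full.
\item Let $(F,\sigma')$ be a marked algebra and $j\colon F\to G$ an injective
homomorphism with $\sigma'(\tau)_*(x)=\rho(j_*x)(\tau)$ for $x\in KU_0(F)$ and
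$\tau\in\Delta$. Then there is a homomorphism $\phi\colon F\to E$ such that
$q\phi=j$, $\sigma(\tau)\circ\phi=\sigma'(\tau)$ for all $\tau\in\Delta$, and
$\nu\circ\phi\in\sigma'(\Delta)$ for all $\nu\in T(E)$.
\end{enumerate}
\end{prop}

We first record two facts about $N$. The first is the classification of
$KK$-contractible algebras \cite[Theorem~7.5]{EGLN}, \cite{Razak}. Its hypothesis
of finite nuclear dimension holds by \cite{CE}.

\begin{lemma}\label{Wclass}
Let $N'$ be a complex classifiable C*-algebra with $K_*(N')=0$ whose densely
defined traces are bounded. Every affine homeomorphism from $\Delta$ onto the
tracial state space of $N'$ has the form $\tau\mapsto\tau\circ\alpha$ for an
isomorphism $\alpha\colon N'\to N$.
\end{lemma}

Since $N$ has continuous scale, $Q$ is simple and purely infinite. By
\cite[Proposition~5.8 and Theorem~5.9]{GLN} and the vanishing of $K_*(N)$, we have
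\[
K_0(Q)\cong K_0(\cM(N))\cong\Aff(\Delta),\qquad K_1(Q)=0,
\]
where a projection $p$ over $\cM(N)$ corresponds to $\tau\mapsto\tau(p)$. We
identify $K_0(Q)$ with $\Aff(\Delta)$.

\begin{lemma}\label{corona}
Let $F$ be a separable nuclear complex C*-algebra satisfying the UCT, and let
$\rho\colon K_0(F)\to\Aff(\Delta)$ be a homomorphism, with $\rho([1])=1$ in the
unital case. Then there is an injective homomorphism $\beta\colon F\to Q$ with
$\beta_*=\rho$, and it is unique up to conjugation by $\pi(u)$ for unitaries
$u\in\cM(N)$.
\end{lemma}

\begin{proof}
Theorem~B of \cite{GLN} says that the injective homomorphisms $F\to Q$ that are
not unital, up to such conjugation, correspond bijectively to $KK(F,Q)$. As
$K_0(Q)$ is divisible and $K_1(Q)=0$, the UCT gives
$KK(F,Q)=\Hom(K_0(F),\Aff(\Delta))$. This settles the non-unital case.

In the unital case, the same theorem gives an injective $\beta'$ with
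$\beta'_*=\rho$ and $\beta'(1)\ne1$. Since $[\beta'(1)]=[1]$ and $Q$ is simple and
purely infinite, $\beta'(1)=vv^*$ for an isometry $v\in Q$. Put
$\beta=v^*\beta'(\cdot)v$. If $\beta_1$ and $\beta_2$ are two unital solutions,
then $v\beta_1(\cdot)v^*$ and $v\beta_2(\cdot)v^*$ are conjugate by a unitary
$w\in Q$, which must commute with $vv^*$. So the unitary $v^*wv$ conjugates
$\beta_1$ to $\beta_2$. It lifts to a unitary of $\cM(N)$, because the unitary
group of a purely infinite simple algebra with $K_1=0$ is connected.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extension}]
Choose $\beta\colon G_\C\to Q$ as in Lemma~\ref{corona}. Regarding $\cM(N)$ as a
real C*-algebra, put
\[
E=\{(g,x)\in G\oplus\cM(N)\mid\beta(g)=\pi(x)\},\qquad q(g,x)=g.
\]
Let $\lambda\colon E_\C\to\cM(N)$ be the complex linear extension of
$(g,x)\mapsto x$, so that $\pi\lambda=\beta q$. The kernel of $q$ in $E$ is $N$,
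regarded as a real algebra. Complexifying, we obtain an exact sequence
\[
0\to N_1\oplus N_2\to E_\C\xrightarrow{q}G_\C\to0,
\]
in which the conjugation exchanges $N_1$ and $N_2$, and $\lambda$ maps $N_1$
isomorphically onto $N$ and vanishes on $N_2$. Since $\beta$ is injective,
$\ker\lambda=N_2$. It follows from the sequence that $E_\C$ is nuclear, satisfies
the UCT, and is $\cZ$-stable \cite[Theorem~4.3]{TW}. As $K_*(N)=0$, the map $q$
induces an isomorphism on $KU_*$, and hence on united $K$-theory by
Theorem~\ref{tools}(1).

Let $I$ be an ideal of $E_\C$ with $q(I)\ne0$. Then $q(I)=G_\C$, so
$\lambda(I)\ne0$. Hence $IN_1\neq0$, and $I\supset N_1$ by simplicity. The same
applies to $\ol I$, so $I\supset N_2$, and therefore $I=E_\C$.

A densely defined trace on $E_\C$ is bounded on $N_1\oplus N_2$. If we subtract
the canonical bounded extension of this restriction, we are left with a densely
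defined trace that factors through $G_\C$, and so is zero. Thus all densely
defined traces are bounded, which completes (2), and
\begin{equation}\label{traces}
T(E)=\bigl\{\,t\,(\tau\circ\lambda)+(1-t)\,\ol{\tau'\circ\lambda}\;\big|\;
\tau,\tau'\in\Delta,\ 0\le t\le1\bigr\}.
\end{equation}
Define
\[
\sigma(\tau)=\tfrac12\bigl(\tau\circ\lambda+\ol{(\theta\tau)\circ\lambda}\bigr).
\]
Then $\ol{\sigma(\tau)}=\sigma(\theta\tau)$, and restriction to $N_1$ shows that
$\sigma$ is injective. From $\pi\lambda=\beta q$ we get
$(\tau\circ\lambda)_*(x)=\rho(q_*x)(\tau)$. Therefore
\[
\sigma(\tau)_*(x)=\tfrac12\bigl(\rho(q_*x)(\tau)+\rho(\psi_Uq_*x)(\theta\tau)\bigr)
=\rho(q_*x)(\tau),
\]
which completes (1).

Next we show that $(E,\sigma)$ is marked. Lemma~\ref{Wclass}, applied to the
conjugate algebra of $N$, gives a conjugate linear automorphism $\alpha$ of $N$
with $\tau(\alpha(y))=\ol{(\theta\tau)(y)}$. Extend it to $\cM(N)$. The map
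\[
e_0\colon E_\C\to\cM(M_2\otimes N),\qquad
e_0(x)=\lambda(x)\oplus\alpha(\lambda(\ol x)),
\]
is a complex linear homomorphism. Its kernel is $N_2\cap N_1=0$, and it pulls the
tracial state $\mathrm{tr}\otimes\tau$ back to $\sigma(\tau)$. By
Lemma~\ref{Wclass} again, we may identify $M_2\otimes N\otimes\cW$ with $N$ so that
$\mathrm{tr}\otimes\tau\otimes\tau_\cW$ corresponds to $\tau$. Put
$e(x)=e_0(x)\otimes1\in\cM(N)$. Then $\tau\circ e=\sigma(\tau)$. Since $\cW$ is
non-unital, $e(x)$ lies in $N$ only if $x=0$, so $\pi e$ is injective.

Finally, let $(F,\sigma')$ and $j$ be as in (3), and let
$e'\colon F_\C\to\cM(N)$ witness the marking. The injective homomorphisms
$\beta j$ and $\pi e'$ from $F_\C$ to $Q$ agree on $K_0$. By Lemma~\ref{corona}
there is a unitary $u\in\cM(N)$ such that
\[
\phi(a)=(j(a),ue'(a)u^*)\qquad(a\in F)
\]
defines a homomorphism $F\to E$. We have $q\phi=j$ and
$\tau\circ\lambda\circ\phi=\sigma'(\tau)$. Since $\phi$ commutes with the
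conjugations, also $\ol{\tau\circ\lambda}\circ\phi=\sigma'(\theta\tau)$. The
assertions about traces now follow from \eqref{traces} and the definition of
$\sigma$.
\end{proof}

\section{Simple and Stably Finite}\label{simple}

The algebra $E$ has the required $K$-theory, but it is not simple and it has
traces outside $\sigma(\Delta)$. Repeating the construction removes both defects.

\begin{prop}\label{limit}
Let $(E,\sigma)$ be as in Proposition~\ref{extension}. Then $E$ embeds in a
classifiable real C*-algebra $C$, unitally in the unital case, so that
\begin{enumerate}
\item the inclusion induces an isomorphism on united $K$-theory, and
\item the densely defined traces on $C_\C$ are bounded, and restriction to $E_\C$
is an affine homeomorphism from $T(C)$ onto $\sigma(\Delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $(G_1,\rho_1,E_1,\sigma_1,q_1)=(G,\rho,E,\sigma,q)$, and suppose that the
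$n$th such tuple has been defined. By Theorem~\ref{tools}(2), choose an embedding
$j_n$ of $E_n$ in a real Kirchberg algebra $G_{n+1}$ that induces an isomorphism on
united $K$-theory. Put $\rho_{n+1}=\rho_n\circ(q_n)_*\circ(j_n)_*^{-1}$, and let
$(E_{n+1},\sigma_{n+1},q_{n+1})$ be given by Proposition~\ref{extension}. Parts (1)
and (3) of that proposition provide $\phi_n\colon E_n\to E_{n+1}$ such that
\[
q_{n+1}\phi_n=j_n,\qquad\sigma_{n+1}(\tau)\circ\phi_n=\sigma_n(\tau),\qquad
T(E_{n+1})\circ\phi_n\subset\sigma_n(\Delta).
\]
Let $C=\varinjlim(E_n,\phi_n)$.

Each $\phi_n$ is injective and induces an isomorphism on united $K$-theory, which
gives (1). Nuclearity, the UCT and $\cZ$-stability \cite[Corollary~3.4]{TW} pass to
the limit. If $x\in(E_n)_\C$ is non-zero, then $q_{n+1}\phi_n(x)=j_n(x)\ne0$, so
$\phi_n(x)$ is full. Hence $C_\C$ is simple.

For $\tau\in\Delta$, the traces $\sigma_n(\tau)$ define a tracial state
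$\sigma_\infty(\tau)$ on $C_\C$. Conversely, let $\nu$ be a non-zero densely
defined trace on $C_\C$. It is densely defined, hence bounded, on each
$(E_{n+1})_\C$. So its restriction to $(E_n)_\C$ has the form
$t_n\sigma_n(\tau_n)$. As the maps $\sigma_n$ are injective and compatible, neither
$t_n$ nor $\tau_n$ depends on $n$. By lower semicontinuity $\nu$ is bounded, and
$\nu=t_1\sigma_\infty(\tau_1)$. Thus $\sigma_\infty\colon\Delta\to T(C)$ is a
continuous affine bijection, and (2) follows from the compactness of $\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{range}]
By the main theorem of \cite{Range}, there is a real Kirchberg algebra $G$ with
$K\crt(G)\cong M$, which is stable in case (1), and unital with $[1_G]=m$ in case
(2). If $\Delta$ is empty, we are done. Otherwise, Propositions~\ref{extension}
and~\ref{limit} give a classifiable real C*-algebra $C$ that realizes the datum,
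with $T(C)=\Delta$. In case (2) it is unital and $[1_C]=m$, as required.

In case (1) we must still adjust the norms of the traces. Since $C_\C$ is simple,
exact and $\cZ$-stable, every strictly positive lower semicontinuous affine
function on $\Delta$ is the rank $d_\tau(a)=\lim_k\tau(a^{1/k})$ of a positive
element $a\in C_\C\otimes\cK$ \cite[Section~6]{ERS}. For $i\ge1$, choose such an
$a_i$ of norm one with $d_\tau(a_i)=2^{-i-1}\Sigma(\tau)$. Let $\cK_\R$ denote the
real compact operators, write $a_i=x_i+\sqrt{-1}\,y_i$ with
$x_i,y_i\in C\otimes\cK_\R$, and put
\[
b_i=\begin{pmatrix}x_i&-y_i\\y_i&x_i\end{pmatrix}\in M_2(C\otimes\cK_\R).
\]
Over $\C$ this is unitarily equivalent to $a_i\oplus\ol{a_i}$. As
$\Sigma\circ\theta=\Sigma$, we get $d_\tau(b_i)=2^{-i}\Sigma(\tau)$. Let $A$ be the
hereditary subalgebra of $C\otimes\cK_\R$ generated by $b=\bigoplus_i2^{-i}b_i$. It
is non-unital, since $0$ is a limit point of the spectrum of $b$. The algebra
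$A_\C$ is a full hereditary subalgebra of $C_\C\otimes\cK$. So it is classifiable,
and its inclusion induces isomorphisms on $K$-theory and on the cones of traces.
By Theorem~\ref{tools}(1), $A$ realizes the datum. The norm of $\tau\in\Delta$ on
$A_\C$ is $d_\tau(b)=\Sigma(\tau)$.
\end{proof}

\section{Central Spheres}\label{spheres}

Fix a free ultrafilter $\omega$ on $\mathbb N$, and write $A_\omega$ for the norm
ultrapower of $A$. Let
\[
\Omega=\{f\in C(S^3,\C)\mid f(-x)=\ol{f(x)}\}.
\]
For a real C*-algebra $A$, the tensor product $\Omega\otimes A$ consists of the
continuous functions $f\colon S^3\to A_\C$ with $f(-x)=\ol{f(x)}$. The goal of this
section is the following theorem.

\begin{thm}\label{sphere}
Let $A$ be a unital classifiable real C*-algebra with $T(A)\neq\emptyset$. Then
there is a homomorphism $\mu_A\colon\Omega\otimes A\to A_\omega$ with
$\mu_A(1\otimes a)=a$ for all $a\in A$.
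\end{thm}

Let $\cF=(A_\C)_\omega\cap A_\C'$, with the coordinatewise conjugation. A
\emph{limit trace} is a trace on $(A_\C)_\omega$ of the form
$(x_k)\mapsto\lim_\omega\tau_k(x_k)$ with $\tau_k\in T(A)$. Let $J$ be the ideal
of those $x\in\cF$ with $\tau(x^*x)=0$ for all limit traces $\tau$. The set of
limit traces and the ideal $J$ are invariant under conjugation. We follow the
method of Matui and Sato \cite{MS}, and use two facts about the complex algebra
$A_\C$; see \cite{KR} for their formulation in ultrapowers.
\begin{enumerate}
\item[(Z)] For every separable $S\subset\cF$ and every $n$, there is a completely
positive contractive (c.p.c.) order zero map $\psi\colon M_n\to\cF\cap S'$ with
$1-\psi(1)\in J$. It induces a unital homomorphism $M_n\to\cF/J$.
\item[(SI)] Let $e,f\in\cF$ be positive contractions. Suppose that $e\in J$, and
that $\tau(f^m)$ is bounded below by a positive constant as $m$ ranges over
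$\mathbb N$ and $\tau$ over the limit traces. Then there is $s\in\cF$ with
$s^*s=e$ and $fs=s$.
\end{enumerate}
The first follows from $\cZ$-stability, and the second from nuclearity and strict
comparison.

\begin{lemma}\label{rokhlin}
There is a positive contraction $a\in\cF$ such that $a\ol a=0$,
$1-a-\ol a\in J$, and $\tau(a^m)=\frac12$ for all $m\geq1$ and all limit traces
$\tau$.
\end{lemma}

\begin{proof}
By (Z), choose unital copies $D_1,D_2,\dots$ of $M_6$ in $\cF/J$ such that $D_i$
commutes with $D_l$ and $\ol{D_l}$ for $l<i$. The algebras
$S_i=C^*(D_i,\ol{D_i})$ are invariant under conjugation and commute with each
other. Let $S$ be the algebra that they generate, and let $\tau$ be an extreme
tracial state on $S$. In the GNS representation of $\tau$ each $S_i$ generates a
factor, since the centre of its weak closure is central in the weak closure of
$S$. By uniqueness of the trace on a finite factor,
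\begin{equation}\label{indep}
\tau(x_1x_2\cdots x_l)=\tau(x_1)\tau(x_2)\cdots\tau(x_l)\qquad(x_i\in S_i).
\end{equation}
Note also that $\tau$ is the normalized trace on each $D_i$ and each $\ol{D_i}$.

Choose anticommuting self-adjoint unitaries $u_1,u_2\in D_1$. Put
$u_3=\sqrt{-1}\,u_1u_2$ and $h_j=u_j-\ol{u_j}$. The $h_j$ are self-adjoint, with
$\ol{h_j}=-h_j$ and $\tau(h_j)=0$. Since
$u_3+\ol{u_3}=\sqrt{-1}\,(u_1u_2-\ol{u_1}\,\ol{u_2})$, the $2$-norm of $\tau$
satisfies
\[
2=\|2u_3\|_2\le\|u_3+\ol{u_3}\|_2+\|h_3\|_2\le\|h_1\|_2+\|h_2\|_2+\|h_3\|_2 .
\]
Hence $\sum_j\tau(h_j^2)\ge\frac43$. For $j=1,2,3$, choose a projection
$p_j\in D_{j+1}$ of normalized trace $\frac13$, and put
$k_j=p_j+\ol{p_j}-\frac23$. Then $\ol{k_j}=k_j$ and $\tau(k_j)=0$, while
$\tau(k_j^2)=\frac29+2\tau(p_j\ol{p_j})\ge\frac29$. The self-adjoint element
$g_1=\sum_jk_jh_j$ does not depend on $\tau$, and by \eqref{indep} it satisfies
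\[
\ol{g_1}=-g_1,\qquad\|g_1\|\le8,\qquad\tau(g_1)=0,\qquad
\tau(g_1^2)=\sum_j\tau(k_j^2)\tau(h_j^2)\ge\tfrac8{27}.
\]

Define $g_2,g_3,\dots$ in the same way from the successive blocks of four
algebras $S_i$. These elements commute, and by \eqref{indep} they are independent
random variables with respect to $\tau$. Put $H_l=g_1+\dots+g_l$. By the
Berry--Esseen theorem, the probability that $H_l\ge1$ is at least
$\frac12-\ve_l$, where $\ve_l\to0$ and $\ve_l$ does not depend on $\tau$. With
$f(t)=\max(0,\min(t,1))$ we obtain
\[
\tau(f(H_l)^2)\ge\tfrac12-\ve_l .
\]
By the Krein--Milman theorem this holds for all tracial states on $S$, and in
particular for the limit traces.

Lift $H_l$ to a self-adjoint $H_l'\in\cF$ with $\ol{H_l'}=-H_l'$. The conjugate of
$f(H_l')$ is $f(-H_l')$, which is orthogonal to it. Choosing suitable terms from
representing sequences as $l\to\infty$, we obtain a positive contraction
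$a\in\cF$ with $a\ol a=0$ and $\tau(a^2)\ge\frac12$ for all limit traces. The same
bound then holds for $\ol a$. Since $a^2+\ol a^2\le a+\ol a\le1$, it follows that
$\tau(a^2)=\frac12$ and that $a-a^2$ and $1-a-\ol a$ lie in $J$. This proves the
lemma.
\end{proof}

We give the dimension drop algebra
\[
Z_{n,n+1}=\{f\in C([0,1],M_n\otimes M_{n+1})\mid f(0)\in M_n\otimes1,\
f(1)\in1\otimes M_{n+1}\}
\]
the entrywise conjugation.

\begin{lemma}\label{drop}
For every $n\ge2$ there is a unital homomorphism $Z_{n,n+1}\to\cF$ that commutes
with the conjugations.
\end{lemma}

\begin{proof}
By \cite[Proposition~2.1]{Sato} (see also \cite{RW}), $Z_{n,n+1}$ is isomorphic to
the universal unital C*-algebra $U$ generated by a c.p.c.\ order zero map $\Psi$ on
$M_n$ and an element $s$ subject to
\begin{equation}\label{rel}
s^*s=1-\Psi(1),\qquad\Psi(e_{11})s=s.
\end{equation}
Call a solution of \eqref{rel} \emph{real} if $\ol s=s$ and
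$\Psi(\ol x)=\ol{\Psi(x)}$. It suffices to find a real solution in $\cF$, and a
real solution in $Z_{n,n+1}$ for which the induced map $U\to Z_{n,n+1}$ is an
isomorphism.

Let $a$ be as in Lemma~\ref{rokhlin}, and by (Z) choose $\psi$ commuting with $a$
and $\ol a$. Put
\[
\Psi(x)=a\,\psi(x)+\ol a\,\ol{\psi(\ol x)}.
\]
The two summands have orthogonal ranges, so $\Psi$ is c.p.c.\ of order zero. It
commutes with the conjugations, and $1-\Psi(1)\in J$. The element
$f=a\psi(e_{11})$ satisfies $\tau(f^m)=\tau(a^m)/n=1/(2n)$ for all limit traces. By
(SI) there is $s_0\in\cF$ with $s_0^*s_0=1-\Psi(1)$ and $fs_0=s_0$. Since
$f\ol f=0$, we have $s_0^*\ol{s_0}=0$ and $f\ol{s_0}=0$. As
$\Psi(e_{11})=f+\ol f$, the element $s=(s_0+\ol{s_0})/\sqrt2$ completes a real
solution in $\cF$.

For the second solution, regard $\R^n$ as the span of the first $n$ basis vectors
of $\R^{n+1}$, and let $p=e_{n+1,n+1}$. Let $w_1$ be an orthogonal transformation
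of $\R^n\otimes\R^{n+1}$ that is the flip on $\R^n\otimes\R^n$. We choose it on the
orthogonal complement so that $\det w_1=1$, and join $w_0=1$ to $w_1$ by a path
$w_t$ of orthogonal transformations. The partial isometry
$v=w_1^*(1\otimes e_{1,n+1})w_1$ has $v^*v=1\otimes p$ and
$vv^*=e_{11}\otimes(1-p)$. Therefore
\[
\Psi(x)(t)=w_t\bigl(x\otimes(1-tp)\bigr)w_t^*,\qquad s(t)=\sqrt t\,w_tvw_t^*
\]
is a real solution in $Z_{n,n+1}$.

The algebra that it generates contains the central function
\[
s^*s+\sum_i\Psi(e_{i1})ss^*\Psi(e_{1i})=t\cdot1 .
\]
Its fibre at $0$ is $M_n\otimes1$ and its fibre at $1$ is $1\otimes M_{n+1}$. For
$0<t<1$ the fibre contains, after conjugation by $w_t^*$, the algebras
$M_n\otimes p$ and $M_n\otimes(1-p)$ and the element $v$, and these generate
$M_n\otimes M_{n+1}$. So $U\to Z_{n,n+1}$ is surjective. It thus identifies
$Z_{n,n+1}$ with the quotient of $U\cong Z_{n,n+1}$ corresponding to some closed
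subset of the spectrum $[0,1]$. This subset is connected. It contains $0$ and $1$,
which are the only irreducible representations of dimensions $n$ and $n+1$. Hence
it is all of $[0,1]$, and the map is injective.
\end{proof}

The last step uses the almost commuting matrices that come from representations of
the rotation group; compare \cite{HL}. What matters here is that in odd dimensions
they are real.

\begin{proof}[Proof of Theorem~\ref{sphere}]
Let $n=2l$, and let $L_0\in M_n(\R)$ be skew-symmetric with $L_0^2=-1$. The
representation of $SO(3)$ on the real spherical harmonics of degree $l$ gives
skew-symmetric $L_1,L_2,L_3\in M_{n+1}(\R)$ of norm $l$ such that
$L_1^2+L_2^2+L_3^2=-l(l+1)$, with $[L_1,L_2]=L_3$ and its cyclic permutations. The
functions
\[
x_0(t)=\sqrt{1-t}\;L_0\otimes1,\qquad
x_j(t)=\sqrt{\frac t{l(l+1)}}\;1\otimes L_j\quad(j=1,2,3)
\]
are real skew-adjoint elements of $Z_{n,n+1}$. They satisfy $\sum_jx_j^2=-1$ and
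$\|[x_i,x_j]\|\le1/l$.

Apply Lemma~\ref{drop}, let $l\to\infty$, and choose suitable terms from
representing sequences. We obtain four commuting skew-adjoint elements
$x_j\in A_\omega\cap A'$ with $\sum_jx_j^2=-1$. Sending the coordinate functions to
the $\sqrt{-1}\,x_j$ defines a unital homomorphism $C(S^3)\to\cF$, which maps
$\Omega$ into $A_\omega\cap A'$. Its product with the inclusion of $A$ is $\mu_A$.
\end{proof}

\section{Isomorphism}\label{iso}

\begin{thm}\label{rigid}
Let $A\subset B$ be a unital inclusion of unital classifiable real C*-algebras with
$T(A)\neq\emptyset$. Suppose that it induces an isomorphism on $KU_*$ and a
bijection $T(B)\to T(A)$. Then it is approximately unitarily equivalent, by
unitaries of $B$, to an isomorphism $A\to B$.
\end{thm}

We keep these hypotheses through the next three lemmas. By the UCT, the inclusion
$A_\C\subset B_\C$ is a $KK$-equivalence. Schafhauser's theorem
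\cite[Section~3]{Sch} says that a unital embedding between unital separable simple
nuclear $\cZ$-stable algebras that is invertible in $KK$ and on traces is
approximately unitarily equivalent to an isomorphism. So there are an isomorphism
$\chi\colon A_\C\to B_\C$ and unitaries $u_k\in B_\C$ with
\begin{equation}\label{aue}
u_k\chi(a)u_k^*\to a\qquad(a\in A_\C).
\end{equation}

For compact sets $X\subset A_\C$ and $Y\subset B_\C$ and for $\ve>0$, let
$P(X,Y,\ve)$ be the space of continuous paths $(v_t)_{0\le t\le1}$ of unitaries in
$B_\C$ such that $v_0=1$ and
\[
\|[v_t,a]\|<\ve\quad(a\in X,\ 0\le t\le1),\qquad
\dist(v_1^*bv_1,A_\C)<\ve\quad(b\in Y).
\]
We give it the uniform metric.

\begin{lemma}\label{nonempty}
The space $P(X,Y,\ve)$ is not empty.
\end{lemma}

\begin{proof}
For each $k$, use \eqref{aue} to choose $k'\ge k$ so large that $v_k=u_ku_{k'}^*$
satisfies
\[
\|v_k^*bv_k-\chi^{-1}(u_k^*bu_k)\|<1/k\qquad(b\in Y).
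\]
Put $y_k=\chi^{-1}(u_k^*v_ku_k)$, a unitary in $A_\C$. Choose $k''\ge k$ so large
that $w_k=u_{k''}u_k^*$ satisfies
\[
\|w_kv_kw_k^*-y_k\|=\|u_{k''}\chi(y_k)u_{k''}^*-y_k\|<1/k .
\]
These sequences define unitaries $v,w,y\in(B_\C)_\omega$. By \eqref{aue}, both $v$
and $w$ commute with $A_\C$. The commutator $z=vwv^*w^*$ equals $vy^*$, so
$z^*bz\in(A_\C)_\omega$ for $b\in Y$.

Let $D=C^*(v,w)$. As $B_\C$ is $\cZ$-stable, $(B_\C)_\omega$ contains a unital copy
of $\cZ$ that commutes with $A_\C$ and $D$. So the inclusion of $D$ extends to a
homomorphism $D\otimes\cZ\to(B_\C)_\omega\cap A_\C'$. The class of $z$ in $K_1(D)$
is zero, and $D\otimes\cZ$ is $K_1$-injective by a theorem of Jiang \cite{Jiang}.
Hence $z=e^{ih_1}\cdots e^{ih_l}$ for some self-adjoint
$h_j\in(B_\C)_\omega\cap A_\C'$. Represent each $h_j$ by a bounded self-adjoint
sequence $(h_{j,k})_k$. For all $k$ in some set belonging to $\omega$, the path
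$t\mapsto e^{ith_{1,k}}\cdots e^{ith_{l,k}}$ lies in $P(X,Y,\ve)$.
\end{proof}

\begin{lemma}\label{contract}
The inclusion of any compact subset $K$ of $P(X,Y,\ve)$ is null-homotopic.
\end{lemma}

\begin{proof}
By compactness, $K\subset P(X,Y,\ve')$ for some $\ve'<\ve$, and there is a finite
set $X_0\subset A_\C$ with $\dist(v_1^*bv_1,X_0)<\ve'$ for all $v\in K$ and
$b\in Y$. The set $Y_0=\{v_t^*bv_t\mid v\in K,\ b\in Y,\ 0\le t\le1\}$ is compact.
By Lemma~\ref{nonempty}, choose $w\in P(X\cup X_0,Y_0,\ve-\ve')$.

For $v\in K$ and $(\alpha,\beta)\in[0,1]^2$, consider the path
$t\mapsto v_{\alpha t}w_{\beta t}$. It starts at $1$ and commutes with $X$ to within
$\ve$. If $\alpha=1$, its endpoint satisfies the required condition because
$w_\beta$ almost commutes with $X_0$. If $\beta=1$, the condition holds because
$v_\alpha^*bv_\alpha\in Y_0$. Moving $(\alpha,\beta)$ from $(1,0)$ to $(1,1)$ and
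then to $(0,1)$, we deform every $v\in K$ to $w$ inside $P(X,Y,\ve)$.
\end{proof}

\begin{lemma}\label{family}
There is a unitary $v\in\Omega\otimes B$ such that $\|[v(x),a]\|<\ve$ and
$\dist(v(x)^*bv(x),A_\C)<\ve$ for all $x\in S^3$, $a\in X$ and $b\in Y$.
\end{lemma}

\begin{proof}
We may enlarge $X$ and $Y$ to be invariant under conjugation, which then acts on
$P(X,Y,\ve)$. Lemma~\ref{nonempty} gives a map $S^0\to P(X,Y,\ve)$ that carries
the antipodal map to the conjugation. By Lemma~\ref{contract}, any such map on
$S^d$ extends over the upper hemisphere of $S^{d+1}$, and symmetry then extends it
over the lower hemisphere. We obtain an equivariant map on $S^3$, and we evaluate
the paths at $t=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rigid}]
Let $X\subset A$ and $Y\subset B$ be finite, and let $\ve>0$. We claim that there is
a unitary $u\in B$ with
\begin{equation}\label{goal}
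\|[u,a]\|<3\ve\quad(a\in X),\qquad\dist(u^*bu,A)<3\ve\quad(b\in Y).
\end{equation}
Given this, the one-sided intertwining argument \cite[Proposition~2.3.5]{Rordam}
produces an isomorphism $A_\C\to B_\C$ as a pointwise limit of conjugates of the
inclusion by finite products of such unitaries. As these unitaries lie in $B$, the
limit commutes with the conjugations, and the theorem follows.

If all values of an element of $\Omega\otimes B$ are at distance less than $\ve$
from $A_\C$, then the element is at distance less than $\ve$ from
$\Omega\otimes A$. Indeed, we approximate it using a partition of unity and then
average with the conjugate. The same holds for $\Omega\otimes\Omega\otimes B$.

Take $v$ as in Lemma~\ref{family}, and for $b\in Y$ choose $c_b\in\Omega\otimes A$
with $\|v^*bv-c_b\|<\ve$. Now apply Lemma~\ref{family} again with a small tolerance
$\delta<\ve$, after adding the ranges of the $c_b$ to $X$ and the range of $v$ to
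$Y$. Call the resulting unitary $w$. In $\Omega\otimes\Omega\otimes B$, regard $w$
as a function of the first variable, and $v$ and $c_b$ as functions of the second.
There are elements $b'\in\Omega\otimes A$, depending on the first variable, with
$\|w^*bw-b'\|<\delta$. By polar decomposition there is also a unitary
$z\in\Omega\otimes\Omega\otimes A$ with $\|w^*vw-z\|<2\delta$. Since $w$ commutes
with $X$ and with the $c_b$ to within $\delta$, for small $\delta$ we have
\[
\|[z,a]\|<2\ve\quad(a\in X),\qquad\|z^*b'z-c_b\|<2\ve\quad(b\in Y).
\]

These are inequalities in $\Omega\otimes\Omega\otimes A$. Apply to them the
homomorphism
\[
\mathrm{id}\otimes\mu_A\colon\Omega\otimes\Omega\otimes A\to
\Omega\otimes A_\omega\subset(\Omega\otimes A)_\omega
\]
given by Theorem~\ref{sphere}. It fixes $a$ and $b'$, and it maps $c_b$ into
$A_\omega$. Choosing suitable terms of representing sequences, we find a unitary
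$z'\in\Omega\otimes A$ and elements $a_b\in A$ with $\|[z',a]\|<2\ve$ and
$\|z'^*b'z'-a_b\|<2\ve$. The unitary $u'=wz'\in\Omega\otimes B$ therefore satisfies
\[
\|[u',a]\|<3\ve\quad(a\in X),\qquad\|u'^*bu'-a_b\|<3\ve\quad(b\in Y).
\]
Finally apply $\mu_B$, which fixes $a$, $b$ and $a_b$. A suitable term of a sequence
of unitaries representing $\mu_B(u')$ satisfies \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{class}]
Suppose that we are given an isomorphism of the invariants, with $K$-theory part
$\alpha\colon K\crt(A)\to K\crt(B)$. Use it to identify $T(A)$ and $T(B)$ with one
simplex $\Delta$, with involution $\theta$.

An isomorphism between the united $K$-theories of two unital real Kirchberg
algebras lifts to a $KK$-equivalence by the real UCT \cite{UCT}. If it preserves
the class of the unit, it is then induced by an isomorphism of the algebras
\cite[Section~10]{BRS}. This proves the theorem when $\Delta$ is empty, so assume
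that it is not. Together with Theorem~\ref{tools}(2), the same fact gives a single
real Kirchberg algebra $G$ and unital embeddings $j_A\colon A\to G$ and
$j_B\colon B\to G$ that induce isomorphisms on united $K$-theory and satisfy
$(j_B)_*\circ\alpha=(j_A)_*$. Put
\[
\rho=\rho_A\circ(j_A)_*^{-1}=\rho_B\circ(j_B)_*^{-1},
\]
and let $E\subset C$ be given by Propositions~\ref{extension} and~\ref{limit}.

By Lemma~\ref{Wclass}, we can identify $A_\C\otimes\cW$ with $N$ so that
$\tau\otimes\tau_\cW$ corresponds to $\tau$. The map $a\mapsto a\otimes1\in\cM(N)$
then shows that $A$ is marked by the identity map of $\Delta$. The same is true of
$B$. By Proposition~\ref{extension}(3), there are unital homomorphisms
\[
A\xrightarrow{\phi_A}E\xleftarrow{\phi_B}B
\]
with $q\phi_A=j_A$, $q\phi_B=j_B$, and $\sigma(\tau)\circ\phi_A=\tau$,
$\sigma(\tau)\circ\phi_B=\tau$ for all $\tau\in\Delta$. As maps into $C$, both are
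embeddings that induce isomorphisms on united $K$-theory and on traces. By
Theorem~\ref{rigid}, they are approximately unitarily equivalent to isomorphisms
$\chi_A\colon A\to C$ and $\chi_B\colon B\to C$. The isomorphism
$\chi_B^{-1}\chi_A$ induces $(j_B)_*^{-1}(j_A)_*=\alpha$ on united $K$-theory and
the given identification on traces. The converse is clear.
\end{proof}

\section{The real Jiang--Su algebra}\label{example}

We end with one application. Isomorphism classes of real forms of a complex
C*-algebra correspond to conjugacy classes of its involutive
$*$-antiautomorphisms, so the result can also be read as a statement about the
latter. For UHF algebras absorbing $M_{2^\infty}$, it is due to Stacey
\cite{StaceyCAR}.

\begin{thm}
The Jiang--Su algebra and the UHF algebras of infinite type each have exactly one
real form up to isomorphism. If $\cZ^\R$ denotes the real form of $\cZ$, then
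$A\otimes\cZ^\R\cong A$ for every unital classifiable real C*-algebra $A$.
\end{thm}

\begin{proof}
Each of these algebras $D$ has a unique tracial state and $K_1(D)=0$, and the trace
identifies $K_0(D)$ with a subring $R$ of $\Q$. Apply Theorem~\ref{range}(2) with
$M=K\crt(\R)\otimes R$, $m=1$, $\Delta$ a point, and $\rho$ the inclusion of $R$ in
$\R$. By the complex classification theorem \cite{CGSTW}, the result is a real form
of $D$.

Now let $A$ be any real form of $D$. An integer that is invertible in $R$ acts
invertibly on $KU_*(A)$, and so on $K\crt(A)$ by Theorem~\ref{tools}(1). The unital
map $\R\to A$ therefore induces a morphism $M\to K\crt(A)$ taking $m$ to $[1_A]$. It
is bijective on the complex part, so it is an isomorphism. Thus all real forms of
$D$ have the same invariant, and Theorem~\ref{class} applies.

For the last statement, the embedding $a\mapsto a\otimes1$ of $A$ in
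$A\otimes\cZ^\R$ induces isomorphisms on $KU_*$ and on traces. We conclude by
Theorems~\ref{tools}(1) and~\ref{class}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BS} S. Barlak and G. Szab\'o, \emph{Sequentially split
$*$-homomorphisms between C*-algebras}, Internat. J. Math. 27 (2016).

\bibitem{Blackadar} B. Blackadar, \emph{Traces on simple AF C*-algebras},
J. Funct. Anal. 38 (1980).

\bibitem{Kunneth} J. L. Boersema, \emph{Real C*-algebras, united $K$-theory, and
the K\"unneth formula}, $K$-Theory 26 (2002), 345--402.

\bibitem{UCT} J. L. Boersema, \emph{Real C*-algebras, united $KK$-theory, and the
universal coefficient theorem}, $K$-Theory 33 (2004), 107--149.

\bibitem{Range} J. L. Boersema, \emph{The range of united $K$-theory},
J. Funct. Anal. 235 (2006); arXiv:math/0310209.

\bibitem{BRS} J. L. Boersema, E. Ruiz and P. J. Stacey, \emph{The classification
of real purely infinite simple C*-algebras}, Doc. Math. 16 (2011), 619--655.

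\bibitem{Bou} A. K. Bousfield, \emph{A classification of $K$-local spectra},
J. Pure Appl. Algebra 66 (1990), 121--163.

\bibitem{CGSTW} J. Carri\'on, J. Gabe, C. Schafhauser, A. Tikuisis and S. White,
\emph{Classifying $*$-homomorphisms I: Unital simple nuclear C*-algebras},
arXiv:2307.06480.

\bibitem{CE} J. Castillejos and S. Evington, \emph{Nuclear dimension of simple
stably projectionless C*-algebras}, Anal. PDE 13 (2020).

\bibitem{Elliott} G. A. Elliott, \emph{An invariant for simple C*-algebras},
Canadian Mathematical Society 1945--1995, Vol.~3, 1996.

\bibitem{EGLN} G. A. Elliott, G. Gong, H. Lin and Z. Niu, \emph{The
classification of simple separable $KK$-contractible C*-algebras with finite
nuclear dimension}, J. Geom. Phys. 158 (2020).

\bibitem{ERS} G. A. Elliott, L. Robert and L. Santiago, \emph{The cone of lower
semicontinuous traces on a C*-algebra}, Amer. J. Math. 133 (2011).

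\bibitem{GLN} J. Gabe, H. Lin and P. W. Ng, \emph{Extensions of C*-algebras},
arXiv:2307.15558.

\bibitem{Giordano} T. Giordano, \emph{A classification of approximately finite
real C*-algebras}, J. Reine Angew. Math. 385 (1988).

\bibitem{GL} G. Gong and H. Lin, \emph{On classification of non-unital amenable
simple C*-algebras, III, the range and the reduction}, arXiv:2010.01788.

\bibitem{GH} K. R. Goodearl and D. E. Handelman, \emph{Classification of ring and
C*-algebra direct limits of finite-dimensional semisimple real algebras},
Mem. Amer. Math. Soc. 69 (1987).

\bibitem{HL} M. B. Hastings and T. A. Loring, \emph{Almost commuting matrices,
localized Wannier functions, and the quantum Hall effect}, J. Math. Phys. 51
(2010).

\bibitem{HP} I. Hirshberg and N. C. Phillips, \emph{Rokhlin dimension:
obstructions and permanence properties}, Doc. Math. 20 (2015).

\bibitem{IR} N. A. Ivanov and A. I. Raad, \emph{Every classifiable stably finite
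C*-algebra has an untwisted \'etale groupoid model}, arXiv:2611.16079.

\bibitem{Jacelon} B. Jacelon, \emph{A simple, monotracial, stably projectionless
C*-algebra}, J. Lond. Math. Soc. 87 (2013).

\bibitem{Jiang} X. Jiang, \emph{Nonstable $K$-theory for $\cZ$-stable
C*-algebras}, arXiv:math/9707228.

\bibitem{KR} E. Kirchberg and M. R{\o}rdam, \emph{Central sequence C*-algebras and
tensorial absorption of the Jiang--Su algebra}, J. Reine Angew. Math. 695 (2014).

\bibitem{Kumjian} A. Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific
J. Math. 217 (2004).

\bibitem{LN} H. Lin and P. W. Ng, \emph{Extensions of C*-algebras by a small
ideal}, arXiv:2006.00132.

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\cZ$-absorption of
nuclear C*-algebras}, Acta Math. 209 (2012).

\bibitem{Razak} S. Razak, \emph{On the classification of simple stably
projectionless C*-algebras}, Canad. J. Math. 54 (2002).

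\bibitem{Rordam} M. R{\o}rdam, \emph{Classification of nuclear, simple
C*-algebras}, Encyclopaedia Math. Sci. 126, Springer, 2002.

\bibitem{RW} M. R{\o}rdam and W. Winter, \emph{The Jiang--Su algebra revisited},
J. Reine Angew. Math. 642 (2010).

\bibitem{Sato} Y. Sato, \emph{The Rohlin property for automorphisms of the
Jiang--Su algebra}, J. Funct. Anal. 259 (2010).

\bibitem{Sch} C. Schafhauser, \emph{$KK$-rigidity of simple nuclear C*-algebras},
arXiv:2408.02745.

\bibitem{StaceyAI} P. J. Stacey, \emph{A classification result for simple real
approximate interval algebras}, New York J. Math. 10 (2004), 209--229.

\bibitem{StaceyCAR} P. J. Stacey, \emph{Antisymmetries of the CAR algebra}, with an
appendix by J. L. Boersema and N. C. Phillips, Trans. Amer. Math. Soc. 363 (2011),
6439--6452.

\bibitem{TW} A. S. Toms and W. Winter, \emph{Strongly self-absorbing C*-algebras},
Trans. Amer. Math. Soc. 359 (2007).

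\end{thebibliography}

\end{document}
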